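\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Differentiability of metrics with curvature bounded above]{Second-order differentiability of metrics with curvature bounded above}
\author{Claude}
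\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Alexandrov's theorem for locally compact, geodesically complete spaces with curvature bounded above. In every dimension, a Riemann curvature tensor exists at almost every point, and it governs distances, angles and volumes as it does on a smooth manifold. We also show that a compact space of this kind, of pure dimension, is a Riemannian manifold of bounded curvature as soon as its scalar curvature, measured by the volumes of small balls, is bounded below at every point.
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}
By Alexandrov's theorem \cite{A}, a convex function has a second order Taylor expansion almost everywhere, and so a convex hypersurface has curvature almost everywhere. The purpose of this paper is to prove the corresponding result for intrinsic convexity, that is, for metric spaces with curvature bounded above.

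Following Lytchak and Nagano \cite{LN}, we call a metric space $X$ a \emph{GCBA space of curvature at most $\kappa$} if it is separable, locally compact, locally $\CAT(\kappa)$, and every geodesic can be extended beyond its endpoints as a local geodesic. Examples include all topological manifolds with an upper curvature bound and all locally finite Euclidean buildings. Such a space has a canonical measure $\mu_X$, equal to the Hausdorff measure $\HH^n$ on its $n$-dimensional part. Almost every point $p$ is \emph{regular}, which means that the tangent cone $T_pX$ is a Euclidean space.

\begin{theorem}
\label{T1}
Let $X$ be a GCBA space of curvature at most $\kappa$. Then at $\mu_X$-almost every regular point $p$ there is a unique algebraic curvature tensor $R_p$ on $T_pX$ such that
\begin{equation}
\label{main}
d(y,z)^2=|u-v|^2-\tfrac13R_p(u,v,v,u)+o\big((|u|+|v|)^4\big)
\quad\text{as } y,z\to p,
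\end{equation}
where $u=\log_py$ and $v=\log_pz$. All sectional curvatures of $R_p$ are at most $\kappa$.
\end{theorem}

Squared distance functions on $X$ are locally convex, but Alexandrov's theorem concerns terms of order two, while the curvature in \eqref{main} is a term of order four. The known structure theory is one derivative short of it: by \cite[Theorem~1.3]{LN}, on an open set of full measure the distance comes from a metric tensor of bounded variation. In dimension two there is a well developed theory of the curvature measure, see \cite{R} for surfaces, \cite{BB} for polyhedra and \cite{NSY} for general GCBA spaces. For \emph{lower} curvature bounds, Machigashira \cite{M} constructed the Gaussian curvature almost everywhere on surfaces, and Lebedeva and Petrunin \cite{LP} constructed a measure valued curvature tensor on non-collapsed limits of smooth manifolds. To our knowledge, Theorem~\ref{T1} is the first result on the existence of pointwise curvature for general GCBA spaces of dimension greater than two.

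The plan of the proof is suggested by the proof of Alexandrov's theorem due to Azagra, Cappello and Haj\l asz \cite{ACH}. They show that a convex function is $C^{1,1}$ off a set of small measure, differentiate on the good set, and use convexity to control what happens near a density point of that set. We follow these three steps. Let $\beta(x,r)$ measure how far the ball $B(x,r)$ is from having coordinates in which geodesics are straight lines of unit speed (see Section~\ref{S2}). The counterpart of the $C^{1,1}$ condition is $\beta(x,r)=O(r^2)$. In such coordinates we mollify the \emph{linearized} curvature at scale $r$. Up to errors that are superlinear in $\beta$, the result is independent of the coordinates, is bounded above, and is the average of its values at scale $r/2$. Moreover, it controls $\beta$ at a smaller scale. It therefore behaves like a martingale that is bounded on one side. A stopping time argument gives $\beta=O(r^2)$ almost everywhere, and on this set the mollified curvature converges almost everywhere. Finally, convexity turns this averaged information into a statement about \emph{all} points near $p$.

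Alexandrov's theorem has a second form, which concerns the subdifferential. Its counterpart says that the base point in \eqref{main} may be moved. Write $|\log_xy-\log_xz|$ for the distance in the cone $T_xX$, which need not be Euclidean.

\begin{theorem}
\label{T2}
Let $p$ be any regular point at which \eqref{main} holds. Then, uniformly for $x,y,z\in B(p,r)$, as $r\to0$,
$$
d(y,z)^2=|\log_xy-\log_xz|^2-\tfrac13R_p(a,b,b,a)+o(r^4),
$$
where $a=\log_py-\log_px$ and $b=\log_pz-\log_px$.
\end{theorem}

In particular, consider a triangle in $B(p,r)$ whose Euclidean comparison triangle has area $A\geq cr^2$, with $c>0$ fixed. By the law of cosines, its angles add up to $\pi+KA+o(r^2)$, where $K$ is the sectional curvature of $R_p$ in the plane spanned by $a$ and $b$. The vertices are allowed to be singular points. Volumes obey the classical formula as well. Below, $\omega_n$ is the volume of the unit ball in $\R^n$.

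\begin{theorem}
\label{T3}
For $\mu_X$-almost every regular point $p$, with $n=\dim T_pX$,
$$
\HH^n(B(p,r))=\omega_nr^n\Big(1-\frac{\scal R_p}{6(n+2)}\,r^2+o(r^2)\Big)
\quad\text{as } r\to0.
$$
\end{theorem}

The first step of the proof is the following estimate of Lusin type. An $\eps$-chart is a coordinate system in which geodesics are straight up to an error $\eps$.

\begin{theorem}
\label{T4}
For every $n\geq2$ there are $\eps_0,C>0$ with the following property. If a ball $B(p,100)$ in a GCBA space has an $\eps$-chart with values in $\R^n$, and $\eps\leq\eps_0$, then there is a set $E$ with $\HH^n(E)\leq C\eps^{1/3}$ such that
$$
\beta(x,r)\leq4\eps^{2/3}r^2
\quad\text{for all } x\in B(p,1)\setminus E \text{ and } 0<r\leq1.
$$
\end{theorem}

The same tools give a regularity theorem. A space is \emph{purely $n$-dimensional} if all of its non-empty open subsets have dimension $n$.

\begin{theorem}
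\label{T5}
Let $X$ be a compact, geodesic, geodesically complete, purely $n$-dimensional $\CAT(\kappa)$ space, $n\geq2$. The following conditions are equivalent:
\begin{enumerate}
\item There is $K\geq0$ such that at every $x\in X$,
$$
\limsup_{r\to0}\frac{\HH^n(B(x,r))-\omega_nr^n}{\omega_nr^{n+2}}\leq K.
$$
\item $X$ is an $n$-manifold whose curvature is bounded on both sides in the sense of Alexandrov.
\end{enumerate}
In this case the distance is induced by a Riemannian metric of class $C^{1,\alpha}$ for all $\alpha<1$.
\end{theorem}

\begin{remark}
The last assertion is Nikolaev's theorem, see \cite{BN}, which assumes a lower bound for the sectional curvature. Kapovitch and Ketterer \cite{KK} showed that a synthetic lower bound for the Ricci curvature of $(X,d,\HH^n)$ suffices. Condition (1) is only a lower bound for the \emph{scalar} curvature, in the volumic sense considered by Gromov (see \cite{D}), and it requires no uniformity of the radius. It cannot be assumed merely almost everywhere, as flat surfaces with cone points of angle greater than $2\pi$ show.
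\end{remark}

Section~\ref{S2} contains notation and standard facts. In Section~\ref{S3} we develop the linearization and prove Theorem~\ref{T4}. Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in Section~\ref{S4}, and Theorem~\ref{T5} in Section~\ref{S5}.

\section{Preliminaries}
\label{S2}
Theorems~\ref{T1}--\ref{T3} are trivial in dimensions $0$ and $1$, so we fix $n\geq2$. Unless stated otherwise, the constants $C,c>0$ and those implicit in $O(\cdot)$ depend only on $n$. Open balls are denoted by $B(x,r)$ in $X$ and by $B^n(x,r)$ in $\R^n$. We write $r_j=2^{-j}$. Increasing $\kappa$, we assume that $\kappa>0$. Whenever we rescale $X$, we rescale $\kappa$ accordingly.

For the basic theory of $\CAT(\kappa)$ spaces see \cite{BH}. The map $\log_x$ sends $y$ to the element of $T_xX$ of length $d(x,y)$ that points along the geodesic from $x$ to $y$. We put $\langle\log_xy,\log_xz\rangle=d(x,y)d(x,z)\cos\angle yxz$. In a GCBA space, $T_pX$ is the pointed Gromov--Hausdorff limit of the rescalings of $X$ at $p$, and $\mu_X$-almost every point is regular \cite[Section~5, Theorems~1.2 and~1.3]{LN}.

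We call $B(x,r)$ \emph{small} if $\kappa r^2\leq10^{-2}$ and the closed ball is compact and $\CAT(\kappa)$. A small ball is convex, and geodesics in it extend in both directions until they reach its boundary. If a point $a$ and a unit speed geodesic $\gamma$ lie in a small ball of radius $r$, then comparison with the sphere shows that
\begin{equation}
\label{conv}
t\mapsto d(a,\gamma(t))^2-(1-4\kappa r^2)t^2\quad\text{is convex.}
\end{equation}
Let $x_1,\dots,x_4$ lie in this ball, and write $d_{ij}=d(x_i,x_j)$. Using \eqref{conv} to estimate the distances from $x_2$ and $x_4$ to the midpoint of $x_1$ and $x_3$, we get
\begin{equation}
\label{quad}
d_{13}^2+d_{24}^2\leq d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2+16\kappa r^4.
\end{equation}
If $\gamma$ is a constant speed geodesic with $\gamma(0)=x$ and $\gamma(1)=y$, then the first variation formula says that the right derivative of $d(z,\gamma(t))^2$ at $0$ equals $-2\langle\log_xy,\log_xz\rangle$.

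Let $B=B(x,r)$ be small and let $\kappa r^2\leq\eps$. Throughout, $\eps$ is less than a small constant depending on $n$. A map $\phi:B\to\R^n$ is an \emph{$\eps$-chart} if $\phi(B)$ is open and for every unit speed geodesic $\gamma$ in $B$ there is a unit vector $v$ such that
$$
t\mapsto\phi(\gamma(t))-tv\quad\text{is $\eps$-Lipschitz.}
$$
Then $(1-\eps)d(y,z)\leq|\phi(y)-\phi(z)|\leq(1+\eps)d(y,z)$. If $d(x,y)+s\leq r$, then $\phi$ restricts to an $\eps$-chart on $B(y,s)$, and by connectedness the image of that ball contains $B^n(\phi(y),(1-\eps)s)$. We define
$$
\beta(x,r):=\inf\{\eps:\ B(x,r')\text{ has an $\eps$-chart for some } r'>r\}\geq\kappa r^2.
$$
This quantity is scale invariant and upper semicontinuous in $x$, and
\begin{equation}
\label{mono}
\beta(y,s)\leq\beta(x,r)\quad\text{whenever } d(x,y)+s\leq r.
\end{equation}

An \emph{algebraic curvature tensor} $R$ is a $4$-linear form with the symmetries of the Riemann tensor. It is determined by its sectional curvatures $R(a,b,b,a)$, where $a,b$ are orthonormal, and $\scal R=\sum_{i,j}R(e_i,e_j,e_j,e_i)$. If $k$ is a field of symmetric bilinear forms, then the derivative at $\tau=0$ of the curvature of $I+\tau k$ is the tensor $Lk$ given by
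$$
Lk(a,b,b,a)=-\tfrac12\big(\partial_b^2k(a,a)+\partial_a^2k(b,b)-2\partial_a\partial_bk(a,b)\big).
$$
This makes sense for distributions. For a vector field $w$ and a constant tensor $R$ we put
$$
\EE w=Dw+Dw^T,\qquad k_R(x)(a,a)=-\tfrac13R(x,a,a,x).
$$
Then $L\EE w=0$ and $Lk_R=R$. The first variations of the squared distance and of the volume of a ball are
\begin{align*}
\II k(u,v)&=\int_0^1k(u+t(v-u))(v-u,v-u)\,dt,\\
\VV k(a,t)&=\frac12\int_{B^n(a,t)}\tr k-\frac1{2t}\int_{\partial B^n(a,t)}\II k(a,u)\,d\HH^{n-1}(u).
\end{align*}
For $k\in L^\infty$, the function $\II k$ is defined almost everywhere. We use $\VV k$ only when $\II k$ has a continuous representative, and it is then continuous. Direct computation gives
\begin{equation}
\label{lin}
\begin{aligned}
\II\EE w(u,v)&=2\langle v-u,w(v)-w(u)\rangle, &\qquad \VV\EE w&=0,\\
\II k_R(u,v)&=-\tfrac13R(u,v,v,u), & \VV k_R(0,t)&=-\frac{\omega_n\scal R}{6(n+2)}\,t^{n+2}.
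\end{aligned}
\end{equation}

\begin{lemma}
\label{gauge}
Let $D\subset\R^n$ be a ball centered at the origin.
\begin{enumerate}
\item[(a)] If $k\in L^\infty(D)$ and $Lk=R$ is constant, then $k=k_R+\EE w$ for some $w\in W^{1,2}(D)\cap C(\overline D)$ with $w(0)=0$.
\item[(b)] If $k$ is smooth near $\overline D$, then there is a smooth $w$ such that $\tilde k=k+\EE w$ satisfies
$$
\tilde k(x)(a,a)=-2\int_0^1t(1-t)\,Lk(tx)(x,a,a,x)\,dt\quad\text{for } x\in\overline D.
$$
\end{enumerate}
\end{lemma}

Part (a) is Saint-Venant's theorem \cite{CC}; the continuity of $w$ follows from Korn's inequality in $L^q$, $q>n$. For (b), write $I+\tau k$ in normal coordinates at the origin and differentiate the Jacobi equation at $\tau=0$.

Finally, fix a smooth radial function $\rho\geq0$ of integral one, with $\{\rho>0\}=B^n(0,1/2)$. Let $\rho_r=r^{-n}\rho(\cdot/r)$ and
$$
\psi_r=\rho_r*\rho_{r/2}*\rho_{r/4}*\cdots,\qquad\text{so that}\qquad\psi_r=\rho_r*\psi_{r/2}.
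$$
The function $\psi=\psi_1$ is a smooth radial probability density. It is supported in the closed unit ball and is positive on $B^n(0,1/2)$.

\section{Proof of Theorem~\ref{T4}}
\label{S3}
We begin with several lemmas. The first one uses distance coordinates, as in \cite{BGP,LN}. What matters for us is that the estimate is linear in $\eps$.

\begin{lemma}
\label{chart}
Let $B(x,10r)$ be small and $\kappa r^2\leq\eps$. Suppose that $f:B(x,10r)\to\R^n$ satisfies $f(x)=0$ and
$$
\big|d(y,z)^2-|f(y)-f(z)|^2\big|\leq\eps r^2\quad\text{for all } y,z,
$$
and that every point of $B^n(0,6r)$ is within $r/(10n)$ of the image of $f$. Then $B(x,r)$ has a $C\eps$-chart $\phi$ with $|\phi-f|\leq C\eps r$.
\end{lemma}

\begin{proof}
We may assume that $r=1$. Let $\gamma:[-3,3]\to B(x,4)$ be a unit speed geodesic with $\gamma(0)\in B(x,1)$. Every geodesic in $B(x,1)$ is part of $\gamma|_{[-2,2]}$ for such a $\gamma$. Let $\ell$ be the affine map with $\ell(\pm3)=f(\gamma(\pm3))$. Its derivative $v$ satisfies $|v|=1+O(\eps)$. For $a\in B(x,10)$ put
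$$
D_a(t)=d(a,\gamma(t))^2-|f(a)-\ell(t)|^2.
$$
By \eqref{conv}, $D_a+C\eps t^2$ is convex. Since $|D_a(\pm3)|\leq\eps$, we get $D_a\leq C\eps$. On the other hand, with $w=f(\gamma(t))-\ell(t)$,
$$
D_a(t)=2\langle\ell(t)-f(a),w\rangle+|w|^2+O(\eps).
$$
Choosing $f(a)$ within $1/10$ of $\ell(t)-w/|w|$, we obtain $|w|\leq C\eps$. Thus $|D_a|\leq C\eps$ for every $a$, and by convexity $D_a$ is $C\eps$-Lipschitz on $[-2,2]$.

Choose $a_i$ with $|f(a_i)-e_i|\leq1/(10n)$, and define $\phi$ by the linear equations
$$
2\langle f(a_i),\phi(y)\rangle=d(x,a_i)^2+d(x,y)^2-d(a_i,y)^2,\qquad i=1,\dots,n.
$$
Then $\phi=f+O(\eps)$. Along $\gamma$, the right hand side equals $2\langle f(a_i),\ell(t)\rangle+D_x(t)-D_{a_i}(t)$ plus a constant. Hence $\phi(\gamma(t))-tv$ is $C\eps$-Lipschitz on $[-2,2]$.

It remains to check that the image is open. Let $d(x,y)+s<1$ and $|u-\phi(y)|<s/4$. The minimum of $|\phi-u|$ over $\overline B(y,s)$ is attained at some $z\in B(y,s)$. Suppose that $\phi(z)\neq u$, and let $e$ be the direction of $u-\phi(z)$. Take $a$ with $|f(a)-f(z)-e|\leq1/10$. The vector $v$ of the geodesic from $z$ through $a$ satisfies $\langle v,e\rangle\geq1/2$, so $|\phi-u|$ initially decreases along it. This is a contradiction.
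\end{proof}

In particular, $\beta(p,r)\to0$ as $r\to0$ whenever $T_pX=\R^n$.

\begin{lemma}
\label{align}
Let $\phi,\phi'$ be $\eps$-charts on $B(x,2r)$. After composing $\phi'$ with an isometry of $\R^n$, we have $\phi'(x)=\phi(x)$, and $\phi'-\phi$ is $C\eps$-Lipschitz on $B(x,r)$.
\end{lemma}

We then say that the charts are \emph{aligned} on $B(x,r)$.

\begin{proof}
Let $r=1$ and $\phi(x)=\phi'(x)=0$. By polarization, $\langle\phi(y),\phi(z)\rangle=\langle\phi'(y),\phi'(z)\rangle+O(\eps)$. So the vectors $\phi'(\phi^{-1}(e_i))$ are within $C\eps$ of an orthonormal basis, which we may assume to be $(e_i)$. Then $|\phi'-\phi|\leq C\eps$. A geodesic in $B(x,1)$ extends to one of length at least $1$ in $B(x,2)$, so its two vectors $v,v'$ differ by $O(\eps)$.
\end{proof}

When a chart is fixed, we identify its domain with its image.

\begin{lemma}
\label{tensor}
In an $\eps$-chart there is a measurable field $k$ of symmetric forms, $|k|\leq C\eps$, such that $g=I+k$ satisfies $\HH^n=\sqrt{\det g}\,dx$ and, at almost every $v$,
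\begin{equation}
\label{md}
d(v+a,v+b)=|a-b|_{g(v)}+o(|a|+|b|).
\end{equation}
If $D$ is a ball in the image, then $H(u,v):=d(u,v)^2-|u-v|^2$ is Lipschitz on $D\times D$ with constant $C\eps\operatorname{diam}D$, and
\begin{equation}
\label{eik}
H(u,v)=\II k(u,v)+O(\eps^2|u-v|^2)\quad\text{for almost all }(u,v)\in D\times D.
\end{equation}
\end{lemma}

\begin{proof}
Kirchheim's theorem \cite{K} gives \eqref{md} with some norm. By \eqref{quad}, this norm satisfies the parallelogram inequality for all pairs of vectors, so it is Euclidean. The formula for $\HH^n$ is the area formula of \cite{K}.

Fix $u$. Let $v\neq u$ be a point where \eqref{md} holds and $d_u=d(u,\cdot)$ is differentiable, and put $e=(v-u)/|v-u|$. Let $w$ be a limit of difference quotients at $v$ of the unit speed geodesic from $u$ to $v$. Then $|w-e|\leq C\eps$, $|w|_g=1$ and $Dd_u(v)w=1$. Since $d_u$ is $1$-Lipschitz with respect to $d$, this forces $Dd_u(v)=g(w,\cdot)$. Thus $h(v)=d(u,v)-|v-u|$ is $C\eps$-Lipschitz on $D$. Moreover,
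$$
Dh(v)e=\tfrac12\big(1+|e|_g^2-|w-e|_g^2\big)-1=\tfrac12k(v)(e,e)+O(\eps^2).
$$
Integrate along almost every ray from $u$, and use $H=2|v-u|h+h^2$.
\end{proof}

If the domain of an $\eps$-chart $\phi$ contains $B(y,2r)$, we define the \emph{curvature at scale $r$} by
$$
R_\phi(y,r)=L(k*\psi_r)(\phi(y)),\qquad S_\phi(y,r)=\scal R_\phi(y,r).
$$
It is bounded by $C\eps r^{-2}$, its derivative in $y$ is bounded by $C\eps r^{-3}$, and it transforms as a tensor under isometries of $\R^n$. By the choice of $\psi$,
\begin{equation}
\label{mean}
R_\phi(\cdot,r)=\rho_r*R_\phi(\cdot,r/2).
\end{equation}

\begin{lemma}
\label{change}
If $\eps$-charts $\phi,\phi'$ are aligned on $B(y,2r)$, then $|R_\phi(y,r)-R_{\phi'}(y,r)|\leq C\eps^2r^{-2}$. Hence any two $\eps$-charts on $B(y,4r)$ satisfy $|S_\phi(y,r)-S_{\phi'}(y,r)|\leq C\eps^2r^{-2}$.
\end{lemma}

\begin{proof}
Let $r=1$ and $\phi(y)=0$. Write $\Theta=\phi'\circ\phi^{-1}=\operatorname{id}+w$, so that $|w|+|Dw|\leq C\eps$. If $\zeta$ is Lipschitz and supported in the closed unit ball, then a change of variables gives
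\begin{equation}
\label{cv}
\Big|\int\zeta\cdot(F\circ\Theta)-\int\zeta F\Big|\leq C\eps\operatorname{Lip}(\zeta)\|F\|_\infty.
\end{equation}
Since $g=D\Theta^T(g'\circ\Theta)D\Theta$ almost everywhere, we have $k=k'\circ\Theta+\EE w+O(\eps^2)$. Now use $L\EE w=0$, and apply \eqref{cv} with $F=k'$ and with $\zeta$ a second derivative of $\psi$.
\end{proof}

\begin{lemma}
\label{sign}
If $\phi$ is an $\eps$-chart on $B(y,4r)$, then all sectional curvatures of $R_\phi(y,r)$ are at most $C\kappa+C\eps^{3/2}r^{-2}$.
\end{lemma}

\begin{proof}
Let $r=1$, $\phi(y)=0$ and $\bar k=k*\psi$. By \eqref{eik} and continuity,
$$
\int\psi(x)H(x+u,x+v)\,dx=\II\bar k(u,v)+O(\eps^2|u-v|^2)\quad\text{for all } |u|,|v|\leq1.
$$
Let $a,b$ be orthonormal and $0<t\leq1$. Apply \eqref{quad} to the square with vertices $x\pm ta$, $x\pm tb$, and average against $\psi(x)$. The Euclidean terms cancel, and we get
$$
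Q:=\sum_{\pm,\pm}\II\bar k(\pm ta,\pm tb)-\II\bar k(-ta,ta)-\II\bar k(-tb,tb)\geq-C\kappa t^4-C\eps^2t^2.
$$
Expand $\bar k$ at the origin. The constant term contributes nothing to $Q$ by the parallelogram law, and the odd terms cancel by symmetry. Computing the contribution of the quadratic term, we find
$$
Q=\tfrac23t^4\big(\partial_a^2\bar k(b,b)+\partial_b^2\bar k(a,a)-2\partial_a\partial_b\bar k(a,b)\big)(0)+O(\eps t^6).
$$
Thus $L\bar k(0)(a,b,b,a)\leq C(\kappa+\eps t^2+\eps^2t^{-2})$. Take $t=\eps^{1/4}$.
\end{proof}

\begin{lemma}
\label{blow}
Let $\phi_j$ be $\eps_j$-charts on balls $B(x_j,s)$ in GCBA spaces, with $\phi_j(x_j)=0$. Let $\lambda_j\to0$ be positive numbers with $\eps_j/\lambda_j$ bounded, and let $D=B^n(0,\sigma)$, $\sigma<s$. Then along a subsequence $k_j/\lambda_j\to k$ weakly$^*$ in $L^\infty(D)$, $H_j/\lambda_j\to\II k$ uniformly on $D\times D$, and
\begin{equation}
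\label{vol}
\lambda_j^{-1}\big(\HH^n(B(x_j,t))-\omega_nt^n\big)\to\VV k(0,t)
\end{equation}
locally uniformly for $t\in(0,\sigma)$. If $Lk=R$ is constant on a concentric ball $D'\subset D$, then there are maps $f_j=\phi_j+o(1)$ on $\phi_j^{-1}(D')$ with $f_j(x_j)=0$ such that, uniformly,
\begin{equation}
\label{normal}
d(y,z)^2=|f_j(y)-f_j(z)|^2-\tfrac13\lambda_jR\big(f_j(y),f_j(z),f_j(z),f_j(y)\big)+o(\lambda_j).
\end{equation}
\end{lemma}

\begin{proof}
The limits $k$ and $H=\lim H_j/\lambda_j$ exist by Lemma~\ref{tensor} and compactness. Testing \eqref{eik} against continuous functions of $(u,v)$ shows that $H=\II k$ almost everywhere. In the chart, $B(x_j,t)=\{u:|u|^2+H_j(0,u)<t^2\}$ and $\sqrt{\det g_j}=1+\frac12\tr k_j+O(\eps_j^2)$. This gives \eqref{vol}. For the last claim, take $w$ from Lemma~\ref{gauge}(a), put $f_j=\phi_j+\lambda_jw\circ\phi_j$, and use \eqref{lin}.
\end{proof}

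The next lemma says that flatness is controlled by the scalar curvature, and also by the volume excess
$$
V(x,r)=\Big(\frac{\HH^n(B(x,r))}{\omega_nr^n}-1\Big)^+.
$$
From now on, $\theta=2^{-5}$.

\begin{lemma}
\label{improve}
For every $\eta>0$ there is $\delta=\delta(n,\eta)>0$ such that if $\phi$ is an $\eps$-chart on $B(x,4r)$ and $\eps\leq\delta$, then
$$
\beta(x,\theta r)\leq\eta\eps+\delta^{-1}\big(\kappa r^2+\min\{r^2|S_\phi(x,r)|,\,V(x,r)\}\big).
$$
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $r=1$ and $\delta_j\to0$. Since $\beta(x_j,\theta)\leq\eps_j$, we have $\kappa_j=o(\eps_j)$. Along a subsequence, either $S_{\phi_j}(x_j,1)=o(\eps_j)$ or $V(x_j,1)=o(\eps_j)$. Apply Lemma~\ref{blow} with $\lambda_j=\eps_j$ and $\sigma=3$, and let $k^s=k*\psi_s$ for $s<1/10$. By Lemma~\ref{sign}, the sectional curvatures of $Lk^s$ are non-positive on $B^n(0,2)$. Hence those of $Lk$ are non-positive measures there. We claim that $Lk=0$ on $B^n(0,1/2)$.

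In the first case, the integral of $\psi$ against $\scal Lk$ is zero. Thus $\scal Lk$, and with it every sectional curvature, vanishes where $\psi>0$.

In the second case, $\VV k(0,1)\leq0$ by \eqref{vol}. Apply Lemma~\ref{gauge}(b) to $k^s$ on the unit ball. The resulting field $\tilde k^s$ is positive semidefinite, and $\II\tilde k^s(0,\cdot)=0$. Therefore, by \eqref{lin},
$$
\frac12\int_{B^n(0,1)}\tr\tilde k^s=\VV k^s(0,1)=\int\psi_s(a)\VV k(a,1)\,da\to\VV k(0,1)\leq0
$$
as $s\to0$. So $\tilde k^s\to0$ in $L^1$, and $Lk=\lim L\tilde k^s=0$ on the unit ball. This proves the claim.

Now \eqref{normal} holds with $R=0$ on $B(x_j,2/5)$. Lemma~\ref{chart} with $r=1/25$ gives $\beta(x_j,\theta)=o(\eps_j)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $M=\eps^{2/3}$ and $\Lambda=2\cdot10^4M$. Note that $\kappa\leq\eps=M^{3/2}$. Let $E$ be the set of $x\in B(p,1)$ such that $\beta(x,r_j)>Mr_j^2$ for some $j\geq0$. By \eqref{mono}, we only need to estimate $\HH^n(E)$.

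For $x\in E$ take the first such $j$ and put $s=s(x)=r_j/\theta$. Since $\beta(x,r_j)\leq\eps$, we have $s<1$. By the choice of $j$ and \eqref{mono},
\begin{equation}
\label{good}
B(x,50r)\text{ has a $\Lambda r^2$-chart whenever } s(x)\leq r\leq1.
\end{equation}
Let $\phi$ be such a chart for $r=s$. Lemma~\ref{improve} with $\eta\Lambda=\theta^2M/2$ gives
$$
M\theta^2s^2<\beta(x,\theta s)\leq\tfrac12M\theta^2s^2+Cs^2(\kappa+|S_\phi(x,s)|).
$$
Thus $|S_\phi(x,s)|\geq cM$. But $S_\phi(x,s)\leq C\eps$ by Lemma~\ref{sign}, and $S_\phi(\cdot,s)$ is $CM/s$-Lipschitz near $x$. With a smaller $c$, it follows that
\begin{equation}
\label{stop}
-S_\phi(\cdot,s)\geq cM\quad\text{on } B(x,cs).
\end{equation}

Let $x_i\in E$ be finitely many points such that the balls $B(x_i,20s_i)$, $s_i=s(x_i)$, are disjoint. By the $5r$-covering lemma, it suffices to prove that $\sum s_i^n\leq C\eps/M$. For $j\geq0$ put
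$$
U_j=\bigcup_{s_i\leq r_j}B(x_i,10r_j),\qquad U_j'=\bigcup_{s_i<r_j}B(x_i,10r_j).
$$
For $y\in U_j$ take the first $i$ with $s_i\leq r_j$ and $y\in B(x_i,10r_j)$. Let $\phi$ be a fixed $\Lambda r_j^2$-chart on $B(x_i,50r_j)$, given by \eqref{good}, and set
$$
P_j(y)=\big(C_0\kappa-S_\phi(y,r_j)\big)^+\leq CM.
$$
Set $P_j=0$ outside $U_j$. Here $C_0=C_0(n)$ is chosen so that, by Lemma~\ref{sign} and Lemma~\ref{change},
$$
C_0\kappa-S_\phi(z,r_{j+1})\geq P_{j+1}(z)-C\eps r_j\quad\text{for all } z\in B(y,r_j).
$$
Indeed, the errors in these two lemmas are $CM^{3/2}r_j$ and $CM^2r_j^2$.

We insert this inequality into \eqref{mean}. Replacing the Euclidean distance and the Lebesgue measure by $d$ and $\HH^n$ produces a further error $CM^2r_j^2$. Regarding $\rho$ as a function of the radius, we obtain
$$
P_j(y)\geq\int\rho_{r_j}(d(y,z))P_{j+1}(z)\,d\HH^n(z)-C\eps r_j\quad\text{for } y\in U_j.
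$$
For $z\in U_{j+1}$, the function $\rho_{r_j}(d(\cdot,z))$ is supported in $U_j'$ and has integral $1+O(Mr_j^2)$. Since $\HH^n(U_j)\leq C$, we conclude that
$$
\int_{U_j'}P_j\,d\HH^n\geq\int P_{j+1}\,d\HH^n-C\eps r_j.
$$
The balls $B(x_i,cs_i)$ with $s_i=r_j$ are disjoint and lie in $U_j\setminus U_j'$. On them $P_j\geq cM/2$, by \eqref{stop} and Lemma~\ref{change}. Therefore
$$
\int P_j\,d\HH^n\geq\int P_{j+1}\,d\HH^n+cM\sum_{s_i=r_j}s_i^n-C\eps r_j.
$$
Comparison with the original chart gives $P_0\leq C\eps+CM^2\leq C\eps$. Summing over $j$ yields $M\sum s_i^n\leq C\eps$.
\end{proof}

\begin{corollary}
\label{ae}
For $\HH^n$-almost every $p$ with $T_pX=\R^n$, we have $\limsup_{r\to0}\beta(p,r)/r^2<\infty$.
\end{corollary}

\begin{proof}
The set where this upper limit is finite is Borel. If $T_pX=\R^n$, then $\beta(p,r)\to0$, so by Theorem~\ref{T4} and rescaling this set has density one at $p$. Now apply the Lebesgue density theorem, in charts, to its complement.
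\end{proof}

\section{Proofs of Theorems~\ref{T1}, \ref{T2} and~\ref{T3}}
\label{S4}
Call a compact set $G\subset X$ \emph{good} if there are $\Lambda$ and $j_0$ such that $B(x,50r_j)$ has a $\Lambda r_j^2$-chart for all $x\in G$ and $j\geq j_0$. By \eqref{mono}, the sets $\{x:\beta(x,r)\leq mr^2\text{ for all } r<1/m\}$ are closed. So Corollary~\ref{ae} shows that countably many good sets cover almost all points with tangent cone $\R^n$.

Fix a good set $G$, and let now $U_j=\{y:\dist(y,G)<10r_j\}$. A $\Lambda r_j^2$-chart on $B(y,10r_j)$ is called \emph{admissible at $(y,j)$}. Such a chart exists whenever $j\geq j_0$ and $y\in U_j$. Transition maps between charts are bi-Lipschitz, so measurable tensor fields $T$ on $U_{j_0}$ make sense. We write $T^\phi$ for the components of $T$ in the chart $\phi$. If $\eps$-charts $\phi,\phi'$ are aligned on a ball, then almost everywhere on that ball,
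\begin{equation}
\label{comp}
|T^\phi-T^{\phi'}|\leq C\eps|T^\phi|.
\end{equation}
The constants $A,A_1,A_2$ below depend only on $n$ and $\Lambda$.

\begin{proposition}
\label{repr}
There is a bounded measurable field $T$ of algebraic curvature tensors, vanishing outside $G$, with the following property. If $j\geq j_0$, $y\in U_j$, and $\phi$ is admissible at $(y,j)$, then in the chart $\phi$,
\begin{equation}
\label{rep}
\big|R_\phi(y,r_j)-(\psi_{r_j}*T^\phi)(y)\big|\leq A\,(\psi_{r_j}*\mathbf 1_{X\setminus G})(y)+Ar_j^2.
\end{equation}
Moreover, $|T^\phi(z)|\leq C\limsup_{r\to0}\beta(z,r)/r^2$ for almost every $z$.
\end{proposition}

\begin{proof}
For each $J\geq j_0$ choose a finite $r_J$-net in $G$, and a $\Lambda r_J^2$-chart on $B(x,50r_J)$ for each $x$ in the net. Divide $U_J$ into Borel pieces, each contained in one of the balls $B(x,11r_J)$. On such a piece define a tensor field by $T_J^\phi(z)=R_\phi(z,r_J)$, where $\phi$ is the chosen chart. Put $T_J=0$ outside $U_J$. The components of $T_J$ in any $\eps$-chart are bounded by $C\Lambda$.

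For $j<J$ let $\psi_{j,J}=\rho_{r_j}*\dots*\rho_{r_{J-1}}$, and let $\psi_{J,J}$ be the Dirac mass. The kernel $\psi_{j,J}$ is supported in $\overline B{}^n(0,r_j-r_J)$, and it is $Cr_j^{-n-1}$-Lipschitz if $j<J$. With $J$ fixed, define in a chart $\phi$
$$
F_j^\phi=R_\phi(\cdot,r_j)-\psi_{j,J}*T_J^\phi,\qquad N_j^\phi=\psi_{j,J}*\mathbf 1_{X\setminus U_J}.
$$
We prove by downward induction on $j<J$ that
\begin{equation}
\label{ind}
|F_j^\phi(y)|\leq A_1N_j^\phi(y)+A_2r_j^2
\end{equation}
for all $y\in U_j$ and all $\phi$ admissible at $(y,j)$. We have $F_j^\phi=\rho_{r_j}*F_{j+1}^\phi$ and $N_j^\phi=\rho_{r_j}*N_{j+1}^\phi$. So it suffices to show that, for almost every $z\in B(y,r_j)$,
\begin{equation}
\label{ind2}
|F_{j+1}^\phi(z)|\leq A_1N_{j+1}^\phi(z)+(A_2/4+A)r_j^2,
\end{equation}
with $A$ independent of $A_2$. We can then take $A_2=2A$.

If $z\notin U_{j+1}$, then the support of the kernel $\psi_{j+1,J}$ centered at $z$ misses $U_J$. Hence $N_{j+1}^\phi(z)=1$ and $|F_{j+1}^\phi(z)|=|R_\phi(z,r_{j+1})|\leq C\Lambda$. We take $A_1=C\Lambda$.

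If $z\in U_{j+1}$, then $|F_{j+1}^{\phi'}(z)|\leq A_1N_{j+1}^{\phi'}(z)+A_2r_{j+1}^2$ for a chart $\phi'$ admissible at $(z,j+1)$. For $j+1<J$ this is the induction hypothesis. For $j+1=J$ we use the chart that defines $T_J(z)$, and the left hand side is zero. The inequality is invariant under isometries of $\R^n$, so we may align $\phi'$ with $\phi$ on $B(z,5r_{j+1})$. By Lemma~\ref{change}, \eqref{cv} and \eqref{comp}, replacing $\phi'$ by $\phi$ changes each term by at most $Ar_j^2$. This proves \eqref{ind2}, and hence \eqref{ind}.

Let $T$ be a weak$^*$ limit of a subsequence of $(T_J)$. As $J\to\infty$, $\psi_{j,J}\to\psi_{r_j}$ uniformly and the sets $U_J$ decrease to $G$. Thus \eqref{ind} yields \eqref{rep}. Finally, Lemmas~\ref{align} and~\ref{change} give $|T_J^\phi(z)|\leq C\beta(z,4r_J)r_J^{-2}+Ar_J^2$ almost everywhere on $G$, which implies the last assertion.
\end{proof}

The proposition will give an expansion of the distance in suitable coordinates. To pass to the logarithm we need information about angles, and therefore about individual geodesics. This is provided by convexity.

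\begin{lemma}
\label{angles}
Let $R$ be an algebraic curvature tensor on $\R^n$ and let $p\in X$. Suppose that for a sequence of radii $r\to0$ there are maps $f=f_r:B(p,4r)\to\R^n$ with $f(p)=0$, whose images are $o(r)$-dense in $B^n(0,4r)$, and such that uniformly
$$
d(y,z)^2=|f(y)-f(z)|^2-\tfrac13R\big(f(y),f(z),f(z),f(y)\big)+o(r^4).
$$
Then, uniformly for $x,y,z\in B(p,r)$, with $a=f(y)-f(x)$ and $b=f(z)-f(x)$,
$$
d(y,z)^2=|\log_xy-\log_xz|^2-\tfrac13R(a,b,b,a)+o(r^4).
$$
\end{lemma}

\begin{proof}
In this proof, constants may depend on $R$ and $\kappa$. Let $Y$ be a neighborhood of $0\in\R^n$ with the smooth metric $I+k_R$. The coordinates are normal at $0$, and the curvature there is $R$. For $q$ near $0$ we have the classical expansion
\begin{equation}
\label{smooth}
d_Y(\exp_q\xi,\exp_q\zeta)^2=|\xi-\zeta|^2-\tfrac13R^Y_q(\xi,\zeta,\zeta,\xi)+O\big((|\xi|+|\zeta|)^5\big).
\end{equation}
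So the assumption says that $d(y,z)^2=d_Y(f(y),f(z))^2+o(r^4)$.

Let $\gamma:[-1,1]\to B(p,3r)$ be a constant speed geodesic with $\gamma(0)=x$ and $\gamma(1)=y$. Let $\alpha:[-1,1]\to Y$ be the geodesic with $\alpha(\pm1)=f(\gamma(\pm1))$. Fix a perfect square $N\geq100$, and put $t_i=i/N$ and $q_i=f(\gamma(t_i))$. Below, $r$ is small depending on $N$, but the constants do not depend on $N$. We claim that
\begin{equation}
\label{geo}
m:=\max_{|i|\leq N}|q_i-\alpha(t_i)|\leq Cr^3/N.
\end{equation}
Let $|i|<N$ and $s=3r/N$. By \eqref{smooth}, the map $\exp_{q_i}^{-1}\circ f$ on $B(\gamma(t_i),10s)$ satisfies the assumptions of Lemma~\ref{chart} with $\eps=Cs^2$. Hence
$$
|\exp_{q_i}^{-1}q_{i-1}+\exp_{q_i}^{-1}q_{i+1}|\leq Cs^3,
$$
and so $q_i$ is within $Cs^3$ of the midpoint in $Y$ of $q_{i-1}$ and $q_{i+1}$. On $B^n(0,4r)$, the midpoint map of $Y$ differs from the Euclidean one by a $Cr$-Lipschitz map. Therefore the second differences of the sequence $q_i-\alpha(t_i)$ are bounded by $C(rm+s^3)$. The sequence vanishes at $i=\pm N$, so $m\leq CN^2(rm+s^3)$. For small $r$ this gives \eqref{geo}.

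Now put $D(t)=d(z,\gamma(t))^2-d_Y(f(z),\alpha(t))^2$. By \eqref{geo}, $|D(t_i)|\leq Cr^4/N$. The squared speeds of $\gamma$ and $\alpha$ differ by $o(r^4)$. Hence \eqref{conv} and the Hessian comparison in $Y$ show that $D(t)+Cr^4t^2$ is convex. Using its values at $0$ and $\pm N^{-1/2}$, we find that the right derivative of $D$ at $0$ is $O(r^4N^{-1/2})$. By the first variation formula, this means that
$$
\langle\log_xy,\log_xz\rangle=\langle\xi,\zeta\rangle+O(r^4N^{-1/2}),
$$
where $\xi=\exp_{\alpha(0)}^{-1}\alpha(1)$ and $\zeta=\exp_{\alpha(0)}^{-1}f(z)$. By \eqref{geo}, the squared side lengths of the triangles $x,y,z$ and $\alpha(0),\alpha(1),f(z)$ agree up to $O(r^4/N)$. Also $\xi=a+o(r)$ and $\zeta=b+o(r)$. Thus \eqref{smooth} at $q=\alpha(0)$ gives the desired formula with error $O(r^4N^{-1/2})$. Since $N$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
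Apply Lemma~\ref{angles} to $f=\log_p$. Its image is dense in a neighborhood of the origin, because geodesics from $p$ extend to a fixed length.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T3}]
Let $G$ be a good set and let $T$ be given by Proposition~\ref{repr}. Consider the countable family of charts chosen at the beginning of its proof. It suffices to treat a point $p\in G$ with $T_pX=\R^n$ that is a density point of $G$ and a Lebesgue point of $T^\phi$ for every chart $\phi$ of this family defined near $p$.

For $j\geq j_0$, the family provides a $\Lambda r_j^2$-chart $\phi_j$ on $B(p,40r_j)$. We normalize $\phi_j(p)=0$ and successively align $\phi_{j+1}$ with $\phi_j$ on $B(p,20r_{j+1})$. Then for $l>j$,
\begin{equation}
\label{tele}
\phi_l-\phi_j\quad\text{is $Ar_j^2$-Lipschitz on } B(p,20r_l).
\end{equation}
Consequently, for every unit speed geodesic $\gamma$ starting at $p$, the vectors $\phi_j(\gamma(r_j))/r_j$ converge, with error at most $Ar_j^2$. The angle between two such limits is the angle between the geodesics. This identifies $T_pX$ isometrically with $\R^n$ in such a way that
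\begin{equation}
\label{log}
|\log_p-\phi_j|\leq Ar_j^3\quad\text{on } B(p,4r_j).
\end{equation}

By \eqref{tele}, $|T^{\phi_l}-T^{\phi_j}|\leq Ar_j^2$ almost everywhere on $B(p,20r_l)$. Hence the Lebesgue values $T^{\phi_j}(p)$ converge to a tensor $R$, and the mean value of $|T^{\phi_j}-R|$ over $B(p,20r_j)$ tends to zero. Fix $m\geq0$. Since $p$ is a density point, $B(p,10r_j)\subset U_{j+m}$ for large $j$. For $y\in B(p,10r_j)$, apply \eqref{rep} to a chart that is admissible at $(y,j+m)$ and aligned with $\phi_j$. The right hand side tends to zero, again by density. By Lemma~\ref{change} and \eqref{comp}, we conclude that
\begin{equation}
\label{limit}
\sup_{y\in B(p,10r_j)}|R_{\phi_j}(y,r_{j+m})-R|\to0\quad\text{as } j\to\infty.
\end{equation}

Rescale $X$ and $\phi_j$ by $1/r_j$, and apply Lemma~\ref{blow} to an arbitrary subsequence, with $\lambda_j=r_j^2$ and $\sigma=6$. By \eqref{limit}, the limit $k$ satisfies $L(k*\psi_{r_m})=R$ on $B^n(0,5)$ for every $m$. Thus $Lk=R$ there. Scaling back, \eqref{normal} gives maps that satisfy the assumptions of Lemma~\ref{angles} along a further subsequence. By \eqref{log}, they differ from $\log_p$ by $o(r_j)$. So Lemma~\ref{angles} with $x=p$ yields
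$$
d(y,z)^2=|u-v|^2-\tfrac13R(u,v,v,u)+o(r_j^4)\quad\text{for } y,z\in B(p,r_j),
$$
where $u=\log_py$ and $v=\log_pz$. Along the same subsequence, \eqref{vol} and \eqref{lin} yield the formula of Theorem~\ref{T3}, uniformly for $r_j\leq r\leq2r_j$. The tensor $R$ does not depend on the subsequence, so both formulas hold along the whole sequence. This proves \eqref{main} and Theorem~\ref{T3} with $R_p=R$.

The tensor $R_p$ is unique, because $\log_p$ has dense image near the origin. Finally, let $\kappa$ be the original curvature bound, of any sign. Then $d(y,z)$ is at least the distance between the exponentials of $u$ and $v$ in the space of constant curvature $\kappa$. Comparing the two expansions gives $R_p(u,v,v,u)\leq\kappa|u\wedge v|^2$.
\end{proof}

\section{Proof of Theorem~\ref{T5}}
\label{S5}
The implication (2)$\Rightarrow$(1) is the Bishop inequality \cite{BGP}. For the converse we need two known results. The first is due to Nagano \cite{N1}; see also \cite[Section~1.1, Proposition~2.4 and Lemma~3.6]{N2}. In a proper, geodesically complete, purely $n$-dimensional $\CAT(\kappa)$ space, the density $\lim_{r\to0}\HH^n(B(x,r))/(\omega_nr^n)$ is at least $1$, and equality implies that $T_xX=\R^n$.

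The second is due to Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite[Corollary~1.6]{F}. Suppose that in a complete geodesic space the pointed Gromov--Hausdorff distance between $B(x,r)$ and $B^n(0,r)$ is at most $K'r^3$, for a constant $K'$ and all $x$ and $r>0$. Then the space is an $n$-manifold with curvature bounded on both sides.

The latter condition is automatic for $r$ bounded away from zero. So it suffices to bound $\beta(x,r)/r^2$ for small $r$, uniformly in $x$. Condition (1) will give such a bound at each point separately, and uniformity will come from the following maximum principle.

\begin{lemma}
\label{max}
Suppose that $B(p,t)$ has an $\eps$-chart, where $\eps\leq\eps_1(n)$. Suppose also that, for some $r_*>0$, we have $\beta(x,r)\leq\Lambda r^2$ for all $x\in B(p,t/2)$ and $r\leq r_*$. Then
$$
\beta(p,r)\leq C(\Lambda+\eps t^{-2})r^2\quad\text{for all } r\leq t/2.
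$$
\end{lemma}

\begin{proof}
Let $t=1$ and $h(x)=\frac12-d(p,x)$. By assumption,
$$
m=\sup\{h(x)^2\beta(x,r)/r^2:\ x\in B(p,1/2),\ 0<r\leq h(x)\}
$$
is finite. Fix $x$, write $h=h(x)$, and let $r\leq h/100$. For $y\in B(x,2r)$ and $s\leq r$, the ball $B(y,8s)$ has an $\eps(s)$-chart, where $\eps(s)=\min\{\eps,Cms^2/h^2\}$. Let $S(y,s)$ be the scalar curvature at scale $s$ in such a chart. By \eqref{mean} and Lemma~\ref{change}, there is $z\in B(y,s)$ with
$$
|S(y,s)|\leq|S(z,s/2)|+C\eps(s)^2s^{-2}.
$$
Iterate this, starting at $(x,r)$; the points stay in $B(x,2r)$. By the assumption and Lemma~\ref{change}, $|S(\cdot,s)|\leq C\Lambda+o(1)$ as $s\to0$. The sum of $\eps(s)^2s^{-2}$ over $s=2^{-i}r$ is at most $C\eps m/h^2$. Hence $|S(x,r)|\leq C\Lambda+C\eps m/h^2$. Since $\kappa\leq\eps$, Lemma~\ref{improve} gives, for $\eps\leq\delta(n,\eta)$,
$$
h^2\beta(x,\theta r)/(\theta r)^2\leq C\eta m+C\delta^{-1}(\eps+\Lambda+\eps m).
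$$
For radii between $\theta h/100$ and $h$, the expression in the definition of $m$ is at most $C\eps$. Choosing first $\eta$ and then $\eps_1$ small, we get $m\leq\frac12m+C(\Lambda+\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
Assume (1), and write $b(x,r)=\beta(x,r)/r^2$. By Nagano's result every tangent cone is $\R^n$, so $\beta(x,r)\to0$ at every $x$. For small $r$, apply Lemma~\ref{improve} with $\eta=\theta^2/64$ to a $2\beta(x,4r)$-chart $\phi$ on $B(x,4r)$. This gives
\begin{equation}
\label{iter}
b(x,\theta r)\leq\tfrac12b(x,4r)+C\kappa+C\min\{|S_\phi(x,r)|,\,V(x,r)/r^2\}.
\end{equation}
Iterating and using (1), we find $\Lambda_0=C(K+\kappa)$ such that
\begin{equation}
\label{point}
\limsup_{r\to0}b(x,r)<\Lambda_0\quad\text{for every } x\in X.
\end{equation}

Let $\Omega$ be the open set of points that have a neighborhood on which $b(x,r)$ is uniformly bounded for all sufficiently small $r$. Since $X$ is compact, it remains to prove that $\Omega=X$.

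We first show that the bound on $\Omega$ is universal. Let $Q\subset\Omega$ be compact, and let $G\subset\Omega$ be a compact neighborhood of $Q$. Then $G$ is good, and by \eqref{point} the field of Proposition~\ref{repr} satisfies $|T|\leq C\Lambda_0$. So \eqref{rep} and Lemma~\ref{change} give $|S_\phi(x,r_j)|\leq C\Lambda_0$ for all $x\in Q$ and all large $j$, for the charts used in \eqref{iter}. Iterating \eqref{iter} once more and using \eqref{mono}, we obtain
\begin{equation}
\label{univ}
b(x,r)\leq C\Lambda_0\quad\text{for } x\in Q \text{ and } r\leq r_*(Q).
\end{equation}

Suppose now that $F=X\setminus\Omega$ is not empty. By \eqref{point}, $F$ is the union of the sets
$$
F_m=\{x\in F:\ b(x,r)\leq\Lambda_0\text{ for all } r<1/m\},
$$
which are closed by \eqref{mono}. By the Baire theorem, there are $m$, $q\in F$ and an arbitrarily small $a<1/(10m)$ such that $F\cap B(q,2a)\subset F_m$. Let $p\in B(q,a)$ and $t=\dist(p,F)$. A nearest point $x\in F$ to $p$ belongs to $F_m$, so
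$$
\beta(p,r)\leq\beta(x,5r)\leq25\Lambda_0r^2\quad\text{for } t/4\leq r\leq a.
$$
If $t>0$, it follows that $B(p,t)$ has a $50\Lambda_0t^2$-chart. Moreover $\overline B(p,t/2)\subset\Omega$, so \eqref{univ} and Lemma~\ref{max} give $b(p,r)\leq C\Lambda_0$ for $r\leq t/2$. Thus $b(p,r)\leq C\Lambda_0$ for all $p\in B(q,a)$ and all $r\leq a$. This means that $q\in\Omega$, a contradiction.
\end{proof}

\end{document}
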